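\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thmintro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\D}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
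\newcommand{\DM}{\mathrm{DM}}
\newcommand{\DMc}{\mathrm{DM}_{\mathrm{c}}}
\newcommand{\DMac}{\mathrm{DM}_{\mathrm{ac}}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\iHom}{\underline{Hom}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Integrality of endomorphisms on $\ell$-adic cohomology]{Integrality of endomorphisms on the $\ell$-adic cohomology of singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an endomorphism of an arbitrary variety in positive characteristic acts on each $\ell$-adic cohomology group with eigenvalues that are algebraic integers, and that its Lefschetz number is an integer. We also show that the characteristic polynomials of all endomorphisms of a given variety have coefficients in the ring of integers of a single number field, and that there are only finitely many possibilities for them as $\ell$ varies. The results hold with motivic coefficients and do not assume resolution of singularities.
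\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $X$ be a variety over $k$, by which we mean a separated $k$-scheme of finite type. For each prime $\ell\neq p$, an endomorphism $u\colon X\to X$ has characteristic polynomials
\[
P^i_\ell(u,t)=\det\bigl(1-tu^*\mid H^i(X,\Ql)\bigr).
\]
When $X$ is smooth and projective, Katz and Messing \cite{KM} deduced from the Weil conjectures that these polynomials lie in $\Z[t]$ and do not depend on $\ell$. An old conjecture predicts the same for every $X$, and also for cohomology with compact support when $u$ is proper. See \cite[\S9]{Man} for this formulation and Illusie's survey \cite{Ill} for the surrounding questions. In characteristic zero the conjecture follows from comparison with integral singular cohomology.

The conjecture makes two assertions. The first is that the eigenvalues of $u^*$ are algebraic integers. The second is that $P^i_\ell(u,t)$ is rational and independent of $\ell$, which includes the independence of $\ell$ of Betti numbers. In this paper we prove the first assertion in general, and we prove both assertions for the alternating product of the $P^i_\ell(u,t)$. We do not prove the second assertion in a single degree, but we reduce the dependence on $\ell$ to finitely many possibilities.

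It is convenient to separate the alternating product according to Deligne's weight filtration~$W$.

\begin{definition}\label{df:zeta}
For $w\in\Z$, the \emph{Lefschetz number} and \emph{zeta function of $u$ in weight $w$} are
\[
L_w(u)=\sum_i(-1)^i\Tr\bigl(u^*\mid\Gr^W_wH^i(X,\Ql)\bigr),\qquad
Z_w(u,t)=\exp\Bigl(\sum_{m\geq1}L_w(u^m)\frac{t^m}{m}\Bigr).
\]
The usual Lefschetz number and zeta function are
\[
L(u)=\sum_wL_w(u),\qquad Z(u,t)=\prod_wZ_w(u,t)=\prod_iP^i_\ell(u,t)^{(-1)^{i+1}}.
\]
\end{definition}

\subsubsection*{Integrality}
Deligne \cite[\S5]{SGA7} proved that the eigenvalues of Frobenius on cohomology with compact support are algebraic integers. Deligne and Lusztig \cite[3.3]{DL} proved that the Lefschetz number with compact support of an automorphism of finite order is an integer. For correspondences on smooth varieties, integrality of the Lefschetz number is due to Bloch and Esnault \cite{BE} when there is a normal crossings compactification, and to Mieda \cite{Mie} in general. Mannisto \cite[Proposition 9.1]{Man} proved the whole conjecture in degrees $0$, $1$, $2\dim X-1$ and $2\dim X$.

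For arbitrary varieties, motivic methods show that $L(u)$ lies in $\Z[1/p]$ and is independent of $\ell$. See Cisinski \cite{Cis}, and the earlier work of Bondarko \cite[\S8.4]{Bon09} and Olsson \cite{Ols} with rational coefficients. To our knowledge this was the strongest general statement for singular $X$. We remove the denominators.

\begin{thmintro}\label{thm:integrality}
Let $u$ be an endomorphism of a variety $X$ over $k$.
\begin{enumerate}
\item For all $i$ and $\ell$, every eigenvalue of $u^*$ on $H^i(X,\Ql)$ is an algebraic integer.
\item For every $w$, the number $L_w(u)$ is an integer, and $Z_w(u,t)$ is a quotient of two coprime polynomials in $1+t\Z[t]$. Both are independent of $\ell$. In particular, $L(u)\in\Z$.
\end{enumerate}
If $u$ is proper, the same holds for cohomology with compact support.
\end{thmintro}

\begin{remark}\label{rmk:p}
Integrality at $p$ cannot follow from an argument that is invariant under universal homeomorphisms. The map $x\mapsto x^{1/p}$ is an automorphism of the perfection of $\mathbb{G}_m$, and it acts on $H^1$ by $1/p$. The natural tool would be a $p$-adic cohomology theory with finitely generated integral cohomology groups. Ertl, Shiho and Sprang \cite{ESS} construct such a theory under strong assumptions on resolution of singularities. Our proof does not use $p$-adic cohomology.
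\end{remark}

\subsubsection*{Dependence on $\ell$}
Theorem~\ref{thm:integrality} concerns one endomorphism at a time. The next result treats all endomorphisms and all primes together.

\begin{thmintro}\label{thm:arithmetic}
Let $G$ be the monoid of endomorphisms of a variety $X$ over $k$. There are a number field $E$ and finitely many finitely generated projective $\cO_E$-modules $\Lambda_1,\dots,\Lambda_r$, each with a linear right action of $G$, with the following property. For every $i$, every $\ell$, and every embedding $E\to\Qlb$, the representation $H^i(X,\Qlb)$ of $G$ has the same semisimplification as one of the representations $\Lambda_j\otimes_{\cO_E}\Qlb$.

The same holds for the monoid of proper endomorphisms acting on $H^i_c(X,\Qlb)$.
\end{thmintro}

Thus, after choosing an embedding $E\to\Qlb$ for each $\ell$, we have $P^i_\ell(u,t)\in\cO_E[t]$ for all $i$, $\ell$ and $u$. Moreover, the primes fall into finitely many classes, which do not depend on $u$, such that $P^i_\ell(u,t)$ depends only on the class of $\ell$.

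\subsubsection*{Motivic coefficients}
Both theorems follow from a statement about motivic sheaves with integer coefficients. Call such a sheaf \emph{almost constructible} if a nonzero integer multiple of its identity factors through a compact object.

\begin{thmintro}\label{thm:motivic}
Almost constructible motivic sheaves on varieties over $k$ are stable under the six operations, and they have $\ell$-adic realizations commuting with these operations. If $M$ is almost constructible over $\Spec k$, then $\End(M)$ has a quotient $\cR(M)$ which is an order in a finite-dimensional semisimple $\Q$-algebra, and through which $\End(M)$ acts on the semisimplification of every $\ell$-adic cohomology group of $M$.
\end{thmintro}

\subsubsection*{Overview of the method}
With resolution of singularities, the motive computing $H^*(X)$ would be an iterated extension of motives of smooth projective varieties. We work with a weaker property: the identity of this motive, multiplied by some integer $N\geq1$, factors through such an extension. The factorization comes from de Jong's alterations \cite{dJ}, and $N$ is the same for all endomorphisms.

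The idea of playing a fixed denominator against all iterates of an operator goes back to Kleiman \cite[\S2]{Kle}, and it is how Mieda treats smooth varieties. On a singular variety that is not proper, endomorphisms are not controlled by cycle classes, and the relevant integral motive is not known to be compact. We obtain the fixed denominator there by a duality argument. We then show that the whole endomorphism ring is a finitely generated abelian group modulo the kernel of its trace forms. This also controls eigenvalues that cancel in the alternating sum, and it gives the uniformity in $\ell$. This last step combines Bondarko's weight decompositions \cite{Bon10} with trace form arguments that Kleiman \cite{Kle} and Jannsen \cite{Jan92} used for numerical equivalence.

\subsubsection*{Outline}
Section~\ref{sec:prelim} proves two lemmas on triangulated categories and states the results we quote. Section~\ref{sec:ac} treats the six operations. In Section~\ref{sec:order} we construct $\cR(M)$ and finish the proof of Theorem~\ref{thm:motivic}. Theorems~\ref{thm:integrality} and~\ref{thm:arithmetic} are proved in Sections~\ref{sec:integrality} and~\ref{sec:ell}, and Section~\ref{sec:examples} gives examples and consequences.

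\section{Preliminaries}\label{sec:prelim}

Throughout, $\ell$ denotes a prime different from $p$, and $a_X\colon X\to\Spec k$ is the structure map of a variety $X$. Subcategories are full and closed under isomorphism.

\subsection{Triangulated categories}

\begin{definition}
Let $\cS$ be a triangulated subcategory of a triangulated category $\cT$. We write $\cS^\natural$ for the subcategory of objects $M$ of $\cT$ such that, for some integer $N\geq1$, the morphism $N\cdot\id_M$ factors through an object of $\cS$.
\end{definition}

\begin{lemma}\label{lm:natural}
With this notation, the following hold.
\begin{enumerate}
\item The subcategory $\cS^\natural$ is thick, and $(\cS^\natural)^\natural=\cS^\natural$.
\item Let $\Phi\colon\cT\to\cT'$ be an exact functor, covariant or contravariant, and let $\cS'\subset\cT'$ be a triangulated subcategory. If $\Phi$ sends a class of generators of $\cS$ into $(\cS')^\natural$, then $\Phi(\cS^\natural)\subset(\cS')^\natural$.
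\item Let $\theta$ be a natural transformation between additive functors, covariant or contravariant, from $\cT$ to a $\Q$-linear category. If $\theta$ is invertible on $\cS$, then it is invertible on $\cS^\natural$.
\end{enumerate}
\end{lemma}

\begin{proof}
A morphism vanishes in the Verdier quotient $\cT/\cS$ exactly when it factors through an object of $\cS$ \cite[Lemma 2.1.26]{Nee}. So $\cS^\natural$ consists of the objects whose identity is torsion in $\cT/\cS$. This condition passes to shifts and retracts. Let $A\to B\to B'\to A[1]$ be a distinguished triangle in $\cT/\cS$ with $N\cdot\id_A=0$ and $N'\cdot\id_{B'}=0$. Then $N'\cdot\id_B$ factors through $A$, so $NN'\cdot\id_B=0$. Hence $\cS^\natural$ is thick. If $N\cdot\id_M$ factors through $M'$, and $N'\cdot\id_{M'}$ factors through $S\in\cS$, then $NN'\cdot\id_M$ factors through $S$. This proves (1).

In (2), thickness gives $\Phi(\cS)\subset(\cS')^\natural$. Since $\Phi$ is additive, it follows that $\Phi(\cS^\natural)$ is contained in $((\cS')^\natural)^\natural=(\cS')^\natural$.

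For (3), choose $\alpha\colon M\to S$ and $\beta\colon S\to M$ with $S\in\cS$ and $\beta\alpha=N$. Since $N$ is invertible in the target, these maps exhibit $\theta_M$ as a retract of $\theta_S$.
\end{proof}

The next lemma is the part of Bondarko's theory of weight structures \cite[\S4.3]{Bon10} that we need, stated as an induction principle.

\begin{definition}
A distinguished triangle $A\to B\to B'\to A[1]$ is \emph{admissible} if $\Hom(A,B')=0$.
\end{definition}

\begin{lemma}\label{lm:induction}
Let $\cT$ be a triangulated category.
\begin{enumerate}
\item In an admissible triangle, every endomorphism $v$ of $B$ extends to an endomorphism $(v_0,v,v_1)$ of the triangle.
\item Let $\cC\subset\cT$ be an additive subcategory with $\Hom(C,C'[i])=0$ for all $C,C'\in\cC$ and $i>0$. Let $\cQ$ be a class of objects, closed under isomorphism, which contains all shifts of objects of $\cC$. Suppose that $\cQ$ contains the middle term of every admissible triangle whose outer terms it contains. Then $\cQ$ contains the triangulated subcategory generated by $\cC$.
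\end{enumerate}
\end{lemma}

\begin{proof}
The composite $A\to B\xrightarrow{v}B\to B'$ is zero, so $A\to B\xrightarrow{v}B$ lifts to some $v_0\colon A\to A$. The pair $(v_0,v)$ can be completed to a morphism of triangles. This proves (1).

For classes of objects $\mathcal A$ and $\mathcal B$, let $\mathcal A*\mathcal B$ be the class of middle terms of distinguished triangles $A\to M\to B\to A[1]$ with $A\in\mathcal A$ and $B\in\mathcal B$. The operation $*$ is associative by the octahedral axiom. The triangulated subcategory generated by $\cC$ is therefore the union of the classes $\cC[n_1]*\cdots*\cC[n_r]$.

If $m\geq n$, every morphism $C'[n]\to C[m+1]$ with $C,C'\in\cC$ vanishes, so $\cC[m]*\cC[n]$ consists of direct sums. Hence $\cC[m]*\cC[n]\subset\cC[n]*\cC[m]$ and $\cC[n]*\cC[n]=\cC[n]$. We may thus assume that $n_1<\cdots<n_r$. There are then no nonzero morphisms from $\cC[n_1]$ to $\cC[n_2]*\cdots*\cC[n_r]$, and (2) follows by induction on $r$.
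\end{proof}

\subsection{Motivic sheaves and their realizations}\label{sec:facts}

Let $H\Z\in\SH(k)$ be Voevodsky's motivic cohomology spectrum. For a variety $X$, let $\DM(X)$ be the homotopy category of modules over $a_X^*H\Z$ in the stable motivic homotopy category $\SH(X)$. The topology is the Nisnevich topology, and $p$ is not inverted. We write $\one_X$ for the unit, $\DMc(X)$ for the subcategory of compact objects, and
\[
\D(M)=\iHom(M,a_X^!\one_k).
\]
Replacing $H\Z$ by $H\Q$ gives a category $\DM(X,\Q)$, which is the category of Beilinson motives \cite[14.2.9, 16.1.7]{CD19}. We use the following standard results.

\begin{itemize}
\item[(M1)] The categories $\DM(X)$ are compactly generated and have the six operations \cite{Ayo}, \cite[2.4.50, \S7.2]{CD19}. We have $f_!\cong f_*$ for $f$ proper, and $f^!\cong f^*(d)[2d]$ for $f$ smooth of relative dimension $d$. For arbitrary morphisms and objects,
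\begin{equation}\label{eq:exchange}
\D f_!\cong f_*\D,\qquad \D f^*\cong f^!\D,\qquad \D(M\otimes M')\cong\iHom(M,\D M').
\end{equation}
The objects $\one_X(n)$ are compact, and $f^*$, $f_!$ and $\otimes$ preserve compact objects \cite[\S4.2]{CD19}.

\item[(M2)] Extension of scalars $M\mapsto M_\Q$ commutes with $f^*$, $f_!$ and $\otimes$, and sends compact generators to compact generators. It is computed by a filtered colimit of copies of $M$, so for compact $C$ we have
\[
\Hom(C_\Q,M_\Q)=\Hom(C,M)\otimes\Q.
\]

\item[(M3)] The category $\DMc(X,\Q)$ of compact objects is generated, as a thick subcategory, by the objects $(g_*\one_Y(n))_\Q$, where $n\in\Z$, the morphism $g\colon Y\to X$ is projective, and $Y$ is connected and smooth over $k$ \cite[Corollary 4.4.3]{CD19}. This is where alterations enter.

\item[(M4)] There are realization functors $\DMc(X,\Q)\to D^b_c(X,\Ql)$ commuting with the six operations \cite[Theorem 7.2.24]{CD16}.

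\item[(M5)] For $Y$ smooth, $\Hom(\one_Y,\one_Y(n)[i])$ is the motivic cohomology group $H^i(Y,\Z(n))$. It vanishes for $i>2n$ and equals $\mathrm{CH}^n(Y)$ for $i=2n$ \cite[Lecture 19]{MVW}. On $\mathrm{CH}^n(Y)$, realization is the cycle class map.
\end{itemize}

We abbreviate $\DM(\Spec k)$ to $\DM(k)$. If $M\in\DM(k)$ and $M_\Q$ is compact, we write $H^i_\ell(M)$ for the $i$th cohomology group of the realization of $M_\Q$.

\subsection{Smooth projective varieties and weights}

Put $h(Y)=a_{Y*}\one_Y$. Let $\cC\subset\DM(k)$ be the category of finite direct sums of objects $h(Y)(n)[2n]$, with $n\in\Z$ and $Y$ smooth, projective and connected.

\begin{proposition}\label{pr:pure}
Let $C,C'\in\cC$.
\begin{enumerate}
\item We have $\Hom(C,C'[i])=0$ for $i>0$.
\item For every $v\in\End(C)$ and every $i$, the trace of $v$ on $H^i_\ell(C)$ is an integer independent of $\ell$.
\end{enumerate}
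\end{proposition}

\begin{proof}
Let $Y$ and $Y'$ be smooth, projective and connected, with $d=\dim Y$. Base change and (M1) give
\[
\Hom\bigl(h(Y),h(Y')(n)[2n+i]\bigr)=H^{2(n+d)+i}\bigl(Y\times Y',\Z(n+d)\bigr).
\]
By (M5), this proves (1) and identifies $\End(h(Y))$ with $\mathrm{CH}^d(Y\times Y)$.

The trace of $v$ is the sum of the traces of its diagonal entries. So (2) amounts to the statement that an integral cycle of codimension $d$ on $Y\times Y$ has, on each $H^j(Y,\Ql)$, an integer trace independent of $\ell$. Over $\overline{\mathbb F}_p$ this is the theorem of Katz and Messing \cite[Theorem 2]{KM}. In general, spread out $Y$ and the cycle over a scheme of finite type over $\mathbb F_p$, and specialize to a closed point. The traces do not change, by smooth and proper base change and the compatibility of cycle classes with specialization.
\end{proof}

Compact objects of $\DM(k,\Q)$, and morphisms between them, descend to finitely generated subfields of $k$ \cite[14.3.1]{CD19}. By (M3) and \cite{Del}, their cohomology groups are mixed Galois representations over these subfields; see \cite{Jan10} for weights over finitely generated fields. Thus $H^i_\ell(M)$ has a functorial weight filtration $W$, and each $\Gr^W_wH^*_\ell$ sends distinguished triangles to long exact sequences. For $C\in\cC$, the group $H^i_\ell(C)$ is pure of weight $i$.

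\section{Almost constructible motivic sheaves}\label{sec:ac}

We now enlarge $\DMc(X)$ to a category that is stable under all six operations.

\begin{definition}
The category of \emph{almost constructible} motivic sheaves on $X$ is
\[
\DMac(X)=\DMc(X)^\natural\subset\DM(X).
\]
We write $\cP(X)$ for the triangulated subcategory of $\DM(X)$ generated by the objects $g_*\one_Y(n)$, where $n\in\Z$, the morphism $g\colon Y\to X$ is projective, and $Y$ is connected and smooth over $k$.
\end{definition}

Note that $\cP(k)$ is the triangulated subcategory generated by $\cC$. If $M$ is almost constructible, then $M_\Q$ is a retract of $C_\Q$ for some compact $C$. So $M_\Q$ is compact, and $M$ has an $\ell$-adic realization by (M4).

\begin{proposition}\label{pr:generation}
We have $\DMac(X)=\cP(X)^\natural$.
\end{proposition}

\begin{proof}
By (M1), $\cP(X)\subset\DMc(X)$. By Lemma~\ref{lm:natural}(1), it remains to show that every compact object $M$ lies in $\cP(X)^\natural$.

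Let $P,P'\in\cP(X)$. By (M2), every morphism $P_\Q\to P'_\Q$ has the form $N^{-1}\phi_\Q$ for some $N\geq1$ and some $\phi\colon P\to P'$. Its cone is then isomorphic to $\mathrm{cone}(\phi)_\Q$. The objects isomorphic to some $P_\Q$ therefore form a triangulated subcategory, and their retracts form a thick subcategory. By (M3), $M_\Q$ is a retract of $P_\Q$ for some $P\in\cP(X)$.

Both $M$ and $P$ are compact, so we may clear denominators in this retraction. We obtain $\alpha\colon M\to P$, $\beta\colon P\to M$ and $N\geq1$ such that $\beta\alpha-N$ vanishes in $\End(M)\otimes\Q$. Choose $N'\geq1$ with $N'(\beta\alpha-N)=0$. Then $(N'\beta)\alpha=NN'\cdot\id_M$.
\end{proof}

The following argument adapts the proof of duality for rational motives in \cite[\S4.4]{CD19}.

\begin{theorem}\label{tm:six}
The categories $\DMac(X)$ are stable under $f^*$, $f_*$, $f_!$, $f^!$, $\otimes$ and $\iHom$. On these categories, $\ell$-adic realization commutes with all six operations.
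\end{theorem}

\begin{proof}
The functors $f^*$, $f_!$ and $\otimes$ are additive in each variable and preserve compact objects, so they preserve almost constructible objects.

Let $g_*\one_Y(n)$ be a generator of $\cP(X)$, with $d=\dim Y$. By (M1),
\[
\D\bigl(g_*\one_Y(n)\bigr)\cong g_*\D\bigl(\one_Y(n)\bigr)\cong g_*\one_Y(d-n)[2d].
\]
This formula has two consequences. First, $\D$ preserves $\DMac(X)$, by Proposition~\ref{pr:generation} and Lemma~\ref{lm:natural}(2). Second, each generator $P$ is isomorphic to $\D P'$ for some $P'\in\cP(X)$. For such a generator on the appropriate variety, and for almost constructible $M$, the formulas \eqref{eq:exchange} give
\[
f_*P\cong\D(f_!P'),\qquad f^!P\cong\D(f^*P'),\qquad\iHom(M,P)\cong\D(M\otimes P').
\]
All three objects are almost constructible. By Proposition~\ref{pr:generation} and Lemma~\ref{lm:natural}(2) again, the functors $f_*$, $f^!$ and $\iHom(M,-)$ preserve almost constructible objects.

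For the second statement, by (M2) and (M4), it suffices to show that $(-)_\Q$ commutes with the three right adjoints. Let $\Phi$ be $f^*$, $f_!$, or $C\otimes-$ with $C$ compact, and let $\Psi$ be its right adjoint. Since $\Phi$ preserves compact objects, for compact $C'$ and arbitrary $M'$ we have
\[
\Hom\bigl(C'_\Q,(\Psi M')_\Q\bigr)=\Hom(\Phi C',M')\otimes\Q=\Hom\bigl(C'_\Q,\Psi(M'_\Q)\bigr).
\]
The objects $C'_\Q$ generate, so the canonical map $(\Psi M')_\Q\to\Psi(M'_\Q)$ is an isomorphism. This treats $f_*$ and $f^!$. It also shows that
\[
\iHom(M,M')_\Q\longrightarrow\iHom(M_\Q,M'_\Q)
\]
is an isomorphism for compact $M$. Lemma~\ref{lm:natural}(3) extends this to almost constructible $M$.
\end{proof}

In particular, $a_{X*}\one_X$ and $a_{X!}\one_X$ are almost constructible, and their cohomology groups are $H^i(X,\Ql)$ and $H^i_c(X,\Ql)$.

\section{Endomorphism rings and traces}\label{sec:order}

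In this section $M$ denotes an object of $\DMac(k)$. By Proposition~\ref{pr:generation}, there are $P\in\cP(k)$, an integer $N\geq1$, and morphisms
\begin{equation}\label{eq:factor}
M\xrightarrow{\ \alpha\ }P\xrightarrow{\ \beta\ }M\qquad\text{with}\qquad\beta\alpha=N\cdot\id_M.
\end{equation}

\subsection{The kernel of the trace forms}

\begin{definition}
Let $J(M)$ be the set of $v\in\End(M)$ such that
\[
\Tr\bigl(vv'\mid H^i_\ell(M)\bigr)=0\qquad\text{for all $v'\in\End(M)$, all $i$, and all $\ell$.}
\]
This is a two-sided ideal, by the cyclic invariance of the trace. We set
\[
\cR(M)=\End(M)/J(M).
\]
\end{definition}

\begin{lemma}\label{lm:J}
The following hold.
\begin{enumerate}
\item The abelian group $\cR(M)$ is torsion-free.
\item The ideal $J(M)$ acts as zero on the semisimplification of the $\End(M)\otimes\Qlb$-module $H^i_\ell(M)\otimes_{\Ql}\Qlb$. In particular, its elements act nilpotently on $H^i_\ell(M)$.
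\item The algebra $\cR(M)\otimes\Q$ has no nonzero nilpotent ideal.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $\Ql$ has characteristic zero.

For (2), let $R$ be the $\Qlb$-algebra of operators on $H^i_\ell(M)\otimes\Qlb$ spanned by $\End(M)$, and let $I\subset R$ be the span of $J(M)$. Then $I$ is a two-sided ideal whose elements have trace zero. All positive powers of an element of $I$ thus have trace zero, so every element of $I$ is nilpotent. Hence $I$ lies in the radical of the finite-dimensional algebra $R$.

For (3), suppose that the class of $v\in\End(M)$ lies in a nilpotent ideal of $\cR(M)\otimes\Q$. For every $v'$, some power of $vv'$ lies in $J(M)$, by (1). By (2), $vv'$ acts nilpotently on each $H^i_\ell(M)$, so its trace vanishes. Therefore $v\in J(M)$.
\end{proof}

\subsection{Finite generation}

\begin{theorem}\label{tm:order}
The abelian group $\cR(M)$ is free of finite rank, and the algebra $\cR(M)\otimes\Q$ is semisimple.
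\end{theorem}

\begin{proof}
By Lemma~\ref{lm:J}, it suffices to prove that $\cR(M)$ is a finitely generated abelian group.

\smallskip\noindent\emph{Step 1: objects of $\cC$ and their shifts.}
Shifting does not change $\cR$, so let $C\in\cC$. Fix one prime $\ell$. Choose $v_1,\dots,v_r\in\End(C)$ whose images span the same $\Ql$-subspace of $\bigoplus_i\End(H^i_\ell(C))$ as the image of $\End(C)$. By Proposition~\ref{pr:pure}(2), the homomorphism
\[
v\longmapsto\Bigl(\Tr\bigl(vv_j\mid H^i_\ell(C)\bigr)\Bigr)_{i,j}
\]
takes values in a free abelian group of finite rank. If $v$ lies in its kernel, then the trace of $vv'$ on $H^i_\ell(C)$ vanishes for all $v'$ and $i$. These traces are independent of $\ell$, so $v\in J(C)$. The kernel is therefore $J(C)$, and $\cR(C)$ is finitely generated.

\smallskip\noindent\emph{Step 2: objects of $\cP(k)$.}
By Proposition~\ref{pr:pure}(1) and Lemma~\ref{lm:induction}(2), it suffices to consider an admissible triangle $A\to B\to B'\to A[1]$ in $\cP(k)$ such that $\cR(A)$ and $\cR(B')$ are finitely generated. Let $T$ be the ring of endomorphisms of this triangle. By Lemma~\ref{lm:induction}(1), the map $T\to\End(B)$ is surjective.

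Suppose that $(v_0,v,v_1)\in T$ satisfies $v_0\in J(A)$ and $v_1\in J(B')$. We claim that $v\in J(B)$. Given $v'\in\End(B)$, lift it to $(v_0',v',v_1')\in T$. The triple $(v_0v_0',vv',v_1v_1')$ acts on the exact sequence
\[
H^i_\ell(A)\longrightarrow H^i_\ell(B)\longrightarrow H^i_\ell(B').
\]
By Lemma~\ref{lm:J}(2) it is nilpotent on the outer terms, hence also on the middle term. So $vv'$ has trace zero on $H^i_\ell(B)$ for all $i$ and $\ell$, which proves the claim.

It follows that $\cR(B)$ is a quotient of the image of $T$ in $\cR(A)\times\cR(B')$. It is therefore finitely generated.

\smallskip\noindent\emph{Step 3: the general case.}
With the notation of \eqref{eq:factor}, consider the additive map
\[
\End(M)\longrightarrow\cR(P),\qquad v\longmapsto\alpha v\beta.
\]
If $v$ lies in its kernel, then for all $v'\in\End(M)$, all $i$, and all $\ell$,
\[
0=\Tr\bigl((\alpha v\beta)(\alpha v'\beta)\mid H^i_\ell(P)\bigr)=N^2\,\Tr\bigl(vv'\mid H^i_\ell(M)\bigr).
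\]
So the kernel is contained in $J(M)$. Thus $\cR(M)$ is a quotient of a subgroup of $\cR(P)$, and it is finitely generated by Step 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:motivic}]
Combine Theorem~\ref{tm:six}, Lemma~\ref{lm:J}(2) and Theorem~\ref{tm:order}.
\end{proof}

\subsection{Lefschetz numbers}

For $v\in\End(M)$, define $L_w(v)$, $L(v)$ and $Z_w(v,t)$ by the formulas of Definition~\ref{df:zeta}, with $H^i_\ell(M)$ in place of $H^i(X,\Ql)$. The following statement is a familiar consequence of weight decompositions; compare \cite[\S8.4]{Bon09}.

\begin{proposition}\label{pr:rational}
The sum $\sum_i\dim H^i_\ell(M)$ is bounded independently of $\ell$. For $v\in\End(M)$ and $w\in\Z$, the number $L_w(v)$ is rational and independent of $\ell$.
\end{proposition}

\begin{proof}
For $C\in\cC$, purity gives $L_w(v)=(-1)^w\Tr(v\mid H^w_\ell(C))$. Both statements then follow, for $C$ and its shifts, from Proposition~\ref{pr:pure}(2) applied to $\id_C$ and to $v$.

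In an admissible triangle, the total dimension for the middle term is at most the sum of those for the outer terms. Also, an endomorphism $v$ of the middle term extends to an endomorphism $(v_0,v,v_1)$ of the triangle. The long exact sequence for $\Gr^W_wH^*_\ell$ then gives $L_w(v)=L_w(v_0)+L_w(v_1)$. By Lemma~\ref{lm:induction}, both statements hold on $\cP(k)$.

In general, \eqref{eq:factor} shows that $H^i_\ell(M)$ embeds in $H^i_\ell(P)$ and that $N\,L_w(v)=L_w(\alpha v\beta)$.
\end{proof}

\section{Integrality of the zeta function}\label{sec:integrality}

We first prove integrality for endomorphisms of motives and then specialize to varieties.

\begin{theorem}\label{tm:integral}
Let $M\in\DMac(k)$ and $v\in\End(M)$.
\begin{enumerate}
\item Every eigenvalue of $v$ on $H^i_\ell(M)$ is an algebraic integer, of degree at most the rank of $\cR(M)$.
\item For every $w$, the number $L_w(v)$ is an integer, and $Z_w(v,t)$ is a quotient of two coprime polynomials in $1+t\Z[t]$. Both are independent of $\ell$.
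\end{enumerate}
\end{theorem}

\begin{proof}
Let $\chi\in\Z[x]$ be the characteristic polynomial of left multiplication by $v$ on the lattice $\cR(M)$. It is monic, and $\chi(v)\in J(M)$ by the Cayley--Hamilton theorem. By Lemma~\ref{lm:J}(2), $\chi(v)$ acts nilpotently on $H^i_\ell(M)$. Every eigenvalue of $v$ is therefore a root of $\chi$. This proves~(1).

By (1), $L_w(v)$ is an algebraic integer. By Proposition~\ref{pr:rational}, it is rational and independent of $\ell$. The same proposition, applied to the powers of $v$, shows that $Z_w(v,t)$ lies in $\Q[[t]]$ and is independent of $\ell$. On the other hand,
\begin{equation}\label{eq:product}
Z_w(v,t)=\prod_i\det\bigl(1-tv\mid\Gr^W_wH^i_\ell(M)\bigr)^{(-1)^{i+1}}
\end{equation}
lies in $\Ql(t)$. A power series over $\Q$ that is rational over an extension field is rational over $\Q$. So $Z_w(v,t)=A(t)/B(t)$ with $A,B\in1+t\Q[t]$ coprime. By \eqref{eq:product}, the reciprocal roots of $A$ and $B$ are eigenvalues of $v$. They are algebraic integers, so $A,B\in\Z[t]$.
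\end{proof}

Endomorphisms of motives arise from correspondences as follows. Let $c_1,c_2\colon\Gamma\to X$ be morphisms of varieties, let $\cF\in\DMac(X)$, and let $\gamma\colon c_1^*\cF\to c_2^!\cF$ be a morphism in $\DM(\Gamma)$. If $c_2$ is proper, the unit for $c_1$ and the counit for $c_2$ give an endomorphism
\begin{equation}\label{eq:star}
a_{X*}\cF\longrightarrow a_{\Gamma*}c_1^*\cF\xrightarrow{\ \gamma\ }a_{\Gamma*}c_2^!\cF\longrightarrow a_{X*}\cF.
\end{equation}
If $c_1$ is proper, they give an endomorphism
\begin{equation}\label{eq:shriek}
a_{X!}\cF\longrightarrow a_{\Gamma!}c_1^*\cF\xrightarrow{\ \gamma\ }a_{\Gamma!}c_2^!\cF\longrightarrow a_{X!}\cF.
\end{equation}

\begin{corollary}\label{co:coefficients}
Let $\cF_\ell$ and $\gamma_\ell$ be the realizations of $\cF$ and $\gamma$. The conclusions of Theorem~\ref{tm:integral} hold for the action of $\gamma_\ell$ on $H^*(X,\cF_\ell)$ when $c_2$ is proper, and on $H^*_c(X,\cF_\ell)$ when $c_1$ is proper.
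\end{corollary}

\begin{proof}
By Theorem~\ref{tm:six}, the objects $a_{X*}\cF$ and $a_{X!}\cF$ are almost constructible, and \eqref{eq:star} and \eqref{eq:shriek} realize to the usual actions of $\gamma_\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integrality}]
Apply Corollary~\ref{co:coefficients} with $\Gamma=X$, $c_1=u$, $c_2=\id_X$, $\cF=\one_X$, and $\gamma$ the canonical isomorphism $u^*\one_X\cong\one_X$. The resulting action is $u^*$.
\end{proof}

\section{Dependence on $\ell$}\label{sec:ell}

The ring $\cR(M)$ does not depend on $\ell$, and $\cR(M)\otimes\Q$ has only finitely many simple modules. This is what limits the variation of cohomology with $\ell$.

\begin{theorem}\label{tm:lattices}
Let $M\in\DMac(k)$. There are a number field $E$ and finitely many $\cR(M)\otimes\cO_E$-modules $\Lambda_1,\dots,\Lambda_r$, finitely generated and projective over $\cO_E$, with the following property. For every $i$, every $\ell$, and every embedding $E\to\Qlb$, the semisimplification of the $\End(M)\otimes\Qlb$-module $H^i_\ell(M)\otimes\Qlb$ is isomorphic to some $\Lambda_j\otimes_{\cO_E}\Qlb$.
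\end{theorem}

\begin{proof}
By Theorem~\ref{tm:order}, there is a number field $E$ such that $\cR(M)\otimes E$ is a product of matrix algebras over $E$. Let $V_1,\dots,V_s$ be its simple modules. Let $U_n\subset V_n$ be the $\cR(M)\otimes\cO_E$-submodule generated by an $E$-basis. Since $\cR(M)$ is a finitely generated abelian group, $U_n$ is finitely generated over $\cO_E$. It is torsion-free, hence projective, and $U_n\otimes_{\cO_E}E=V_n$.

Fix $i$, $\ell$, and an embedding $E\to\Qlb$. By Lemma~\ref{lm:J}(2), the semisimplification in the statement is a module over $\cR(M)\otimes\Qlb$. The simple modules of this algebra are the $V_n\otimes_E\Qlb$. So the semisimplification is isomorphic to
\[
\Bigl(\bigoplus_{n=1}^sU_n^{\oplus m_n}\Bigr)\otimes_{\cO_E}\Qlb
\]
for some integers $m_n\geq0$. By Proposition~\ref{pr:rational}, the $m_n$ are bounded independently of $i$, $\ell$, and the embedding. Only finitely many modules $\bigoplus_nU_n^{\oplus m_n}$ can therefore occur.
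\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arithmetic}]
Take $M=a_{X*}\one_X$. For $u\in G$, let $[u]\in\cR(M)$ be the class of the endomorphism of $M$ constructed in the proof of Theorem~\ref{thm:integrality}. An endomorphism of $M$ that vanishes on every $H^i_\ell(M)$ lies in $J(M)$. Hence $[\id_X]=1$ and $[uu']=[u'][u]$. Every left $\cR(M)$-module thus has a right action of $G$, and the result follows from Theorem~\ref{tm:lattices}. For cohomology with compact support, use $M=a_{X!}\one_X$.
\end{proof}

\section{Examples and consequences}\label{sec:examples}

\subsection{Pure cohomology and links}

When the weights separate the degrees, Theorem~\ref{thm:integrality} gives the whole conjecture.

\begin{corollary}
Let $u$ be an endomorphism of a variety $X$. Suppose that $H^i(X,\Ql)$ is pure of weight $i$ for all $i$ and $\ell$. Then each $P^i_\ell(u,t)$ lies in $\Z[t]$ and is independent of $\ell$.
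\end{corollary}

\begin{proof}
By \eqref{eq:product}, we have $P^i_\ell(u,t)=Z_i(u,t)^{(-1)^{i+1}}$.
\end{proof}

\begin{example}
Let $X$ be proper and \'etale locally a quotient of a smooth variety by a finite group, whose order may be divisible by $p$. Then $X$ is a $\Ql$-homology manifold for every $\ell$, so its cohomology is pure \cite[\S3.3]{Del}. The corollary applies to every endomorphism of $X$.
\end{example}

\begin{example}
Let $i\colon Z\to X$ be a closed immersion with open complement $j\colon U\to X$. Suppose that $u$ restricts to endomorphisms of both $Z$ and $U$. By Theorem~\ref{tm:six}, the object $\cF=i^*j_*\one_U$ is almost constructible. Base change provides a morphism $(u|_Z)^*\cF\to\cF$. So Corollary~\ref{co:coefficients} applies to the action of $u$ on the cohomology $H^*(Z,i^*Rj_*\Ql)$ of the link of $Z$, with no hypothesis on the singularities of $X$.
\end{example}

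\subsection{Congruences and automorphisms}

The classical congruences for the Lefschetz numbers of iterates now hold at $p$ as well as at the other primes.

\begin{corollary}
For every endomorphism $u$ of a variety and every $m\geq1$,
\[
\sum_{d\mid m}\mu(m/d)\,L(u^d)\equiv0\pmod m,
\]
where $\mu$ is the M\"obius function. In particular, $L(u^{p^r})\equiv L(u^{p^{r-1}})\pmod{p^r}$ for $r\geq1$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:integrality}, $Z(u,t)\in1+t\Z[[t]]$. So $Z(u,t)=\prod_{m\geq1}(1-t^m)^{-e_m}$ for unique integers $e_m$. Taking logarithmic derivatives gives $L(u^m)=\sum_{d\mid m}de_d$, and M\"obius inversion shows that the displayed sum is $me_m$.
\end{proof}

\begin{corollary}
Let $X$ be a variety. There is a homomorphism $\Aut(X)\to\GL_n(\Z)$, for some $n$, whose kernel acts unipotently on all the groups $H^i(X,\Ql)$ and $H^i_c(X,\Ql)$. The eigenvalues of an automorphism $u$ on these groups are algebraic units, and
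\[
\prod_i\det\bigl(u^*\mid H^i(X,\Ql)\bigr)^{(-1)^i}=\pm1.
\]
\end{corollary}

\begin{proof}
Let $M=a_{X*}\one_X\oplus a_{X!}\one_X$. As in the proof of Theorem~\ref{thm:arithmetic}, the map $u\mapsto[u^{-1}]$ is a homomorphism from $\Aut(X)$ to $\cR(M)^\times$. This group acts faithfully on the lattice $\cR(M)$ by left multiplication. The kernel of the homomorphism acts unipotently on cohomology by Lemma~\ref{lm:J}(2).

Applying Theorem~\ref{thm:integrality}(1) to $u$ and $u^{-1}$ shows that the eigenvalues are units. Up to sign, the displayed product is the ratio of the leading coefficients of the denominator and numerator of $Z(u,t)\in\Q(t)$. It is therefore a rational algebraic unit.
\end{proof}

\subsection{Traces in the Grothendieck--Witt ring}

Let $k_0$ be a perfect field of odd characteristic $p$. A compact object $M$ of $\SH(k_0)$ becomes dualizable after inverting $p$, by a theorem of Riou \cite[Corollary B.2]{Rio}. By Morel's computation of the endomorphisms of the sphere spectrum \cite{Mor}, an endomorphism $v$ of $M$ then has a trace $\Tr(v)\in\GW(k_0)[1/p]$. For the iterates of an endomorphism of a smooth variety, these traces are the coefficients of the $\mathbb A^1$-logarithmic zeta function of \cite{BHSVW}.

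\begin{corollary}
For every endomorphism $v$ of a compact object of $\SH(k_0)$, the trace $\Tr(v)$ lies in $\GW(k_0)$.
\end{corollary}

\begin{proof}
Write $\GW(k_0)=\Z\oplus I$, where $I$ is the kernel of the rank. Since $-1$ is a sum of two squares in $k_0$, the group $I$ is killed by $4$. Hence $\GW(k_0)[1/p]=\Z[1/p]\oplus I$, and it suffices to show that $\Tr(v)$ has integer rank.

Pull $M$ back to an algebraic closure $k$ of $k_0$ and tensor with $H\Z$. This gives a compact object of $\DM(k)$ with an endomorphism $v'$. The composite of these functors with $\ell$-adic realization is symmetric monoidal, so it sends $\Tr(v)$ to $L(v')$. The induced ring homomorphism $\GW(k_0)[1/p]\to\Ql$ kills the torsion group $I$, so it is the rank. Finally, $L(v')\in\Z$ by Theorem~\ref{tm:integral}.
\end{proof}

\begin{remark}
Our argument uses the ring structure on global endomorphisms. It does not show that the individual local terms in the Lefschetz--Verdier formula on a singular variety are integers. Nor does it show that the finitely many possibilities in Theorem~\ref{thm:arithmetic} coincide, which is what remains of the conjecture stated in the introduction.
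\end{remark}

\end{document}
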